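\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\sA}{\mathcal A}\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Generic generation and abelian varieties]{Generic generation in characteristic $p>0$ and the characterization of abelian varieties without ordinarity}
\author{Claude}
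\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kawamata's characterization of abelian varieties and Ueno's Conjecture K in every positive characteristic, for the usual Kodaira dimension, when the generic Albanese fiber has dimension at most two or, more generally, has a regular good minimal model. This includes all threefolds. Both statements follow from a structure theorem valid in every Kodaira dimension. No Frobenius stable pluricanonical forms are needed, and the geometric generic fiber may be non-reduced.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Varieties of Kodaira dimension zero}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. Hacon and Patakfalvi \cite{HP} proved that the Albanese morphism of $X$ is surjective if the Frobenius stable Kodaira dimension $\kappa_S(X)$ is zero, and used this to characterize ordinary abelian varieties. Their hypothesis is stronger than $\kappa(X)=0$, and it already fails for a supersingular elliptic curve. Hacon, Patakfalvi and Zhang \cite{HPZ} left open whether $\kappa(X)=0$ and $b_1(X)=2\dim X$ force $X$ to be birational to an abelian variety.

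Given a morphism $a:X\to A$ to an abelian variety, let $X\to Y\to A$ be its Stein factorization and $X_\eta$ the generic fiber over $Y$. Its Kodaira dimension is computed over $k(Y)$. A \emph{regular good minimal model} of $X_\eta$ is a regular projective variety $W$ over $k(Y)$, birational to $X_\eta$, with $K_W$ semi-ample. It need not be smooth or geometrically reduced. Such a model exists whenever $\kappa(X_\eta)\ge0$ and $\dim X_\eta\le2$, by the minimal model and abundance theorems for surfaces over arbitrary fields \cite{Tan18,Tan20}.

\begin{thm}\label{t-zero}
Let $X$ be a smooth projective variety over $k$ with $\kappa(X)=0$, and let $a:X\to A$ be its Albanese morphism. Assume that $\dim X-\dim a(X)\le2$ or, more generally, that $X_\eta$ has a regular good minimal model.
\begin{enumerate}
\item The morphism $a$ is surjective, $a_*\sO_X=\sO_A$, and $\kappa(X_\eta)=0$. In particular $b_1(X)\le2\dim X$.
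\item $X$ is birational to an abelian variety if and only if $b_1(X)=2\dim X$.
\item There are an isogeny $B\to A$ and a normal projective birational model $X^\natural\to A$ of $a$ such that $X^\natural\times_AB\cong X^\natural_0\times B$ over $B$. Here $X^\natural_0$ is the scheme theoretic fiber over the origin.
\end{enumerate}
\end{thm}

The conclusions are trivial if $a$ is constant. So they hold for all threefolds with $\kappa=0$ in every characteristic, and for all such fourfolds whose Albanese image is not a curve. They are the case $\kappa(X)=0$ of the next result.

\begin{thm}\label{t-main}
Let $a:X\to A$ be a morphism from a smooth projective variety to an abelian variety, and assume that $X_\eta$ has a regular good minimal model. Then there are a homomorphism of abelian varieties $\iota:B\to A$ with finite kernel, a normal projective birational model $X^\natural\to A$ of $a$, and an action of $B$ on $X^\natural$ lifting its action on $A$ by translations, such that
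\[
\kappa(X)=\kappa(X_\eta)+\dim a(X)-\dim B .
\]
\end{thm}

\begin{cor}\label{c-iitaka}
Let $X\to S$ be a fibration of smooth projective varieties, with $S$ of maximal Albanese dimension. If the generic fiber $X_\eta$ has dimension at most two, or has a regular good minimal model, then $\kappa(X)\ge\kappa(X_\eta)+\kappa(S)$.
\end{cor}

One would like to have \eqref{t-zero} with no hypothesis on $X_\eta$. We do not prove this. In particular, for fibers of dimension at least three our result complements the surjectivity theorem of \cite{HP} and does not contain it.

\subsection{Earlier results}
Over $\mathbb C$, the Albanese morphism of a variety with $\kappa=0$ is a fibration by Kawamata \cite{Kaw81}. He proved subadditivity and birational splitting for fibers with good minimal models in \cite{Kaw85}. Cao and P\u aun \cite{CP} proved subadditivity over abelian varieties for arbitrary fibers.

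In characteristic $p$, the case $\dim X_\eta=0$ of \eqref{t-zero} is proved in \cite{HPZ}, which also removes the assumption $p\nmid\deg a$ from \cite{HP}. Baudin \cite{Bau24,Bau25} studies the fibers of $a$ and gives effective versions, assuming that Frobenius stable forms exist. For the usual Kodaira dimension, \cite{Bau24} treats curve fibers when $p\ge5$, assuming resolution of singularities. Abundance and subadditivity for irregular threefolds were obtained through the minimal model program by Zhang \cite{Zha} for $p>5$ and by Xu \cite{Xu} for $p>3$. When $-K_X$ is nef, in particular when $K_X\equiv0$, the Albanese morphism was studied in \cite{PZ,EP,Eji23}, and Fan and Zhang \cite{FZ} removed the assumptions on its geometric fibers.

In \eqref{t-main} the total space need not be minimal, and only a birational model of the generic fiber is constrained. Some condition on the base is needed in \eqref{c-iitaka}, since subadditivity fails in general \cite{CEKZ}.

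\subsection{Generic generation in positive characteristic}
The Cartier modules used in \cite{HP} can be nilpotent in our setting, so we twist by a divisor $L$ that is ample on the fibers of the relative Iitaka fibration $X\dashrightarrow Z$. The difficulty is to choose $L$ so that it adds no positivity coming from $Z$. This is done in \eqref{t-gen}, with constants that do not change under \'etale covers of $Y$. The Fourier--Mukai transform then produces an algebra of homogeneous vector bundles whose $\operatorname{Proj}$ is birational to $X$.

Several ideas come from elsewhere. Proposition \ref{p-wp} adapts the argument of Popa and Schnell \cite{PS}, as Ejiri \cite{Eji22} did for generic fibers with nef canonical divisor. Normalizing a polarization by a determinant goes back to Viehweg \cite{Vie}. That idea and the passage from flat algebras to products are used in \cite{Cao,PZ,Eji23,FZ}. Homogeneous bundles are extracted from finite cohomology support loci in \cite{HP,HPZ,Zha,Bau24}. The steps that let us avoid conditions on the geometric fibers are the replacement of Viehweg's fiber products by the determinants of Subsections \ref{ss-rel} and \ref{ss-det}, and the injectivity statement \eqref{p-inj}.

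\subsection{Organization}
Section 2 contains the facts we need on Cartier operators and abelian varieties. Section 3 proves the generation theorem, in which abelian varieties play no role. Section 4 proves the results stated above.

\section{Preliminaries}

Throughout, $q=p^e$ and $F$ is the absolute Frobenius. Divisors are Weil divisors on normal varieties, and their sections are viewed as rational functions. For $\bQ$-divisors we write $M\succeq M'$ if $M-M'$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor. By taking norms, this can be checked after a finite surjective pullback. If $\Gamma$ is a big divisor on a projective variety and $\Delta$ is any divisor, then $H^0(i\Gamma+\Delta)\neq0$ for all $i\gg0$.

\subsection{The Cartier operator}
Let $\bK$ be a function field over $k$. A nonzero rational top form fixes a canonical divisor $K$ on each normal model of $\bK$, also over intermediate fields. It identifies the trace of $F^e$ with a nonzero additive map $\phi^e:\bK\to\bK$ satisfying
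\[
\phi^e(x^qy)=x\phi^e(y),\qquad \phi^e(\sO(K+qM))\subseteq\sO(K+M).
\]
We use Fujita vanishing \cite{Fuj}: for $\sF$ coherent and $L$ ample on a projective scheme over a field, there is a $j_0$ such that $\sF(M)$ has no higher cohomology whenever $M-j_0L$ is nef.

\begin{lem}\label{l-cartier}
Let $V$ be a normal projective variety of dimension $r$ over a field finitely generated over $k$, with function field $\bK$. Let $L$ be an ample base point free Cartier divisor.
\begin{enumerate}
\item Let $\bK_0$ be the function field of the image of $V$ under $|L|$. For any divisor $\Theta$, for $e\gg0$ and $i\ge(r+1)q$, the space $H^0(\Theta+iL)$ spans $\bK$ over $\bK_0^q$.
\item Let $V$ be regular, $L$ very ample of degree $\delta$, and $M-(r+2)L$ nef. If $e\gg0$, $0\le i\delta<q$ and $0\ne\sigma\in H^0(iL)$, then $\phi^e(\sigma H^0(K+qM-iL))$ generates $\sO_V(K+M)$.
\item If $V$ is regular, there is a $j_0$ such that $\phi^e(H^0(K+qM))=H^0(K+M)$ for all $e$ whenever $M-j_0L$ is nef.
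\end{enumerate}
\end{lem}
\begin{proof}
(1) By Serre vanishing, the direct image of $F^e_*\sO(\Theta+iL)$ on projective space is $0$-regular, hence globally generated.

(2) By Fujita vanishing, $F^e_*\sO(K+qM-iL)$ is $0$-regular. Cutting with $r-1$ general hyperplanes through a geometric point shows that $\sigma$ has order at most $i\delta<q$ at every closed point $x$. Thus $\sigma\notin\mathfrak m_x^{[q]}$. As $V$ is regular, $\phi^e(\sigma\,\cdot)$ is a surjection of sheaves onto $\sO(K+M)$.

(3) Apply Fujita vanishing to the kernel of $F_*\omega_V\to\omega_V$, twisted by $M,pM,p^2M,\dots$.
\end{proof}

\subsection{Generation along the generic fiber}\label{ss-free}
Let $g:X\to T$ be a dominant morphism of normal varieties, with $T$ projective. Assume that the generic fiber is isomorphic in codimension one to a normal projective variety $V$ over $k(T)$. If $g$ is not equidimensional, we only pull back Cartier divisors and their rational multiples.

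Write $\langle M\rangle\subseteq H^0(V,M)$ for the $k(T)$-span of $H^0(X,M)$. A $\bQ$-divisor $\Psi$ that is ample on $V$ is \emph{free} if $\langle j\Psi\rangle$ is base point free on $V$ for some divisible $j>0$. Freeness is preserved by $\bQ$-linear equivalence and by adding $g^*\Delta$ with $\Delta\succeq0$.

A divisor $\Gamma$ on $T$ is \emph{spanning} if it is big and $H^0(q\Gamma)$ spans $k(T)$ over $k(T)^q$ for $e\gg0$. In that case, for $e\gg0$,
\begin{equation}\label{e-lift}
\phi^e\big(\langle K+qM\rangle\big)\subseteq\langle K+M+g^*\Gamma\rangle .
\end{equation}
Indeed, $\langle K+qM\rangle$ is spanned over $k(T)^q$ by $H^0(q\Gamma)\cdot H^0(K+qM)$.

\begin{lem}\label{l-module}
Let $\Psi$ be free and $\Theta$ a divisor. There is a Cartier divisor $\Delta_0$ on $T$ such that $\langle\Theta+i\Psi+g^*\Delta_0\rangle=H^0(V,\Theta+i\Psi)$ for all integers $i\ge0$ with $i\Psi$ integral.
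\end{lem}
\begin{proof}
The system $\langle j\Psi\rangle$ defines a finite morphism on $V$. So $\bigoplus_iH^0(V,\Theta+i\Psi)$ is a finite module over $\operatorname{Sym}\langle j\Psi\rangle$. Choose $\Delta_0$ to clear the vertical poles of finitely many generators.
\end{proof}

\begin{prop}\label{p-wp}
Assume that $V$ is regular and $K_V$ is nef. Let $L$ be a divisor on $X$ that is very ample of degree $\delta$ on $V$. Let $\Gamma$ be spanning, and suppose that $L+g^*\Delta\succeq0$. Then
\[
K+\epsilon(L+g^*\Delta)+4g^*\Gamma
\]
is free for every rational $0<\epsilon<1/\delta$.
\end{prop}
\begin{proof}
Put $\Psi=K+\epsilon(L+g^*\Delta)$. Since $\Gamma$ is big, $\Psi+tg^*\Gamma$ is free for $t\gg0$. Let $t_0$ be the infimum of the positive rational numbers $t$ with this property. Fix $j$ such that $j\epsilon$ and $j\epsilon\Delta$ are integral and $j\epsilon\ge\dim V+2$. Set $M=j\Psi-K$, and fix $0\ne\sigma\in H^0(i_0(L+g^*\Delta))$.

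Take a rational $t>t_0$, and put $u=\lceil(j-1)t\rceil+1$ and $i=i_0\lfloor\epsilon q/i_0\rfloor$. The divisor
\[
\Theta_e=K+qM-i(L+g^*\Delta)
\]
differs from $q(j-1)\Psi$ by one of finitely many $\bQ$-divisors. By \eqref{l-module}, applied to $\Psi+tg^*\Gamma$, we have $\langle\Theta_e+qu\,g^*\Gamma\rangle=H^0(V,\Theta_e)$ for $e\gg0$. Multiply by $\sigma^{i/i_0}$ and apply \eqref{e-lift} and point (2) of \eqref{l-cartier}. This shows that $\langle j\Psi+(u+1)g^*\Gamma\rangle$ is base point free. Hence $jt_0\le(j-1)t+3$. Letting $t\to t_0$ gives $t_0\le3$.
\end{proof}

\subsection{Direct images under non-proper morphisms}

\begin{lem}\label{l-field}
Let $\bK/\bF$ be finitely generated, with $\bF$ algebraically closed in $\bK$. For $e\gg0$ the field $\bK^q\bF$ is separable over $\bF$, and a given finite $\bF$-linearly independent subset of $\bK$ is linearly independent over $\bK^q\bF$.
\end{lem}
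\begin{proof}
If $x$ is a transcendence basis, then $\bK^q\bF$ is separable algebraic over $\bF(x^q)$ for $e\gg0$. Choose a smooth model over $\bF$ of one such field. An element of $\bigcap_e\bK^q\bF$ has constant Taylor series at a general geometric point of this model, so it lies in $\bF$.

The $\bK$-spans of the spaces of linear relations over $\bK^q\bF$ decrease with $e$, so they stabilize. The reduced echelon basis of the limit has entries in every $\bK^q\bF$, hence in $\bF$. The limit is therefore zero.
\end{proof}

\begin{lem}\label{l-coh}
Let $f:U\to Z$ be an equidimensional morphism as in Subsection \ref{ss-free}, with $k(Z)$ algebraically closed in $k(U)$. Assume that every prime divisor of $Z$ is dominated by a prime divisor of $U$. Then $f_*\sO_U(\Theta)$ is coherent and reflexive for every divisor $\Theta$, and $f_*\sO_U(f^*\Delta)=\sO_Z(\Delta)$.
\end{lem}
\begin{proof}
The generic stalk $H^0(V,\Theta)$ has finite dimension over $k(Z)$. By \eqref{l-field}, each coordinate function on it extends to a $k(U)^q$-linear map $\lambda:k(U)\to k(U)$ for some $q$. Since $\sO(\Theta)$ is locally finitely generated over $\sO_U^q$, there is a divisor $\Theta'$ with $\lambda(\sO(\Theta))\subseteq\sO(\Theta')$. If $f^*\Delta_0$ dominates the vertical part of $\Theta'$, then $\lambda(f_*\sO(\Theta))\subseteq\sO_Z(\Delta_0)$. This proves coherence. The other claims are checked at the generic points of divisors.
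\end{proof}

\subsection{Abelian varieties and the Fourier--Mukai functor}\label{ss-av}
A coherent sheaf on an abelian variety $B$ is \emph{homogeneous} if it is isomorphic to all its translates. Equivalently, it is an iterated extension of elements of $\hat B=\Pic^0(B)$, which we call its \emph{weights}. The Fourier--Mukai transform identifies these bundles with the sheaves of finite length on $\hat B$ \cite{Muk78,Muk81}. We use the following consequences.
\begin{itemize}
\item Homogeneous bundles are closed under kernels, images, tensor products, and pullback and pushforward by isogenies.
\item They decompose canonically according to their weights.
\item Homogeneous subsheaves and quotients of a trivial bundle are trivial.
\item If all weights are torsion, the pullback by some $[n]$ is trivial, because $[p]^*$ kills $H^1(B,\sO_B)$.
\end{itemize}
We regard $F^e$ as an isogeny by twisting the $k$-structure of its source. Put $V^0(\sF)=\{P\in\hat B\mid H^0(\sF\otimes P)\ne0\}$, and let $\varphi_H:B\to\hat B$ be the isogeny of an ample line bundle $H$.

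\begin{lem}\label{l-FM}
Let $\sF$ be coherent on $B$ with $V^0(\sF)$ finite. There are a homogeneous bundle $h\sF$ and a map $h\sF\to\sF$ with the following properties.
\begin{enumerate}
\item $\Hom(\sV,h\sF)\to\Hom(\sV,\sF)$ is bijective for every homogeneous $\sV$.
\item For each ample $H$ there is an $m_0$ such that
\[
H^0(\alpha^*h\sF\otimes H')\to H^0(\alpha^*\sF\otimes H')
\]
is bijective whenever $\alpha:B'\to B$ is an isogeny and $\alpha^*H\equiv mH'$ with $m\ge m_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g=\dim B$, and let $T=R\hat S\circ R\mathcal Hom(-,\sO_B[g])$ be the contravariant equivalence used in \cite{HP}. The complex $T\sF$ lies in degrees $\le0$. By duality and base change, $\sG=\mathcal H^0(T\sF)$ is supported on $-V^0(\sF)$; see the proof of \cite[Corollary 3.2.1]{HP}. Define $h\sF\to\sF$ as the map corresponding to $T\sF\to\sG$. Point (1) holds because $T\sV$ is a sheaf in degree zero.

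For (2), put $\sW=\hat\alpha^*(R\hat SH')^\vee$, a vector bundle on $\hat B$. Then $T((\alpha_*H')^\vee)=\sW^\vee[g]$, so $H^0(\alpha^*\sF\otimes H')$ is dual to $H^0(T\sF\otimes\sW)$. It suffices to show that the sheaves $\mathcal H^j(T\sF)\otimes\sW$ have no higher cohomology. Resolving the $\mathcal H^j(T\sF)$ for $g$ steps by sums of line bundles, we reduce to $\sN\otimes\sW$ for finitely many line bundles $\sN$, independent of $\alpha$ and $H'$.

We have $\hat\alpha\varphi_H\alpha=\varphi_{H'}\circ[m]$. So by \cite[3.11]{Muk81}, the pullback of $\sN\otimes\sW$ by $\varphi_H\alpha$ is a sum of line bundles numerically equivalent to $\alpha^*(mH+\varphi_H^*\sN)$. These are ample for $m\ge m_0$. The transform exchanges pullback by an isogeny with pushforward by the finite dual isogeny \cite[3.4]{Muk81}. Hence the transform of $\sN\otimes\sW$ is a sheaf in degree zero, which gives the vanishing.
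\end{proof}

\begin{lem}\label{l-dominate}
Let $u:U\to C$ be a morphism from a normal variety to an abelian variety, and let $H$ be ample on $C$. Suppose that $u_*\sO(\Psi)$ is coherent and that $H^0(\Psi+u^*P)\ne0$ for all $P\in\hat C$. Then $\Psi\succeq\epsilon u^*H$ for some $\epsilon>0$.
\end{lem}
\begin{proof}
By generic base change, the product of $\sO(\Psi)\boxtimes\sN$ with the Poincar\'e bundle has a nonzero section on $U\times\hat C$, for some line bundle $\sN$. For $p\nmid N$, let $u_N:U_N\to C$ be a component of the base change of $u$ by $[N]$. Pull the section back by $x\mapsto(x,y-\varphi_H(u_N(x)))$ with $y\in\hat C$ general. We obtain a nonzero section of $\Psi+u_N^*R$, where $R\equiv\varphi_H^*\sN-2NH$. For $N\gg0$ the divisor $-R-N^{-2}[N]^*H$ is ample. So $\Psi\succeq N^{-2}u^*H$ on $U_N$, and hence on $U$.
\end{proof}

\section{Generic generation}

\subsection{Notation and statement}\label{ss-not}
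Let $X\to Y$ be a fibration from a smooth projective variety to a normal projective variety, and let $W$ be a regular good minimal model of $X_\eta$. Let $W\to W_c$ be the contraction defined by $K_W$ and $G$ its generic fiber. Then $G$ is regular and $K_G$ is torsion. Put
\[
\bE=k(Y)\ \subseteq\ \bF=k(W_c)\ \subseteq\ \bK=k(X),\qquad\kappa=\dim W_c=\kappa(X_\eta).
\]
Choose $\rho>0$ such that $\rho K_W$ is the pullback of a very ample $\sO_{W_c}(1)$.

Taking closures of graphs, flattening \cite{RG} and normalizing, we find morphisms of normal projective varieties $\tilde X\xrightarrow{f}Z\to Y$ such that $k(Z)=\bF$ and $f$ is equidimensional, together with birational morphisms $\tilde X\to X$ and $\tilde X_\eta\to W$. After replacing $\rho$ by a multiple, we can write
\[
\rho K_{\tilde X}\sim\tilde D:=f^*D+E.
\]
Here $D$ is a divisor on $Z$, and $E\ge0$ does not contain the whole preimage of any prime divisor of $Z$. The horizontal components of $E$ are the divisors exceptional over $G$.

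Set $U=\tilde X\setminus\operatorname{Supp}E$. Then \eqref{l-coh} applies to $f:U\to Z$ with $V=G$, and $\rho K_U\sim f^*D$. Over any open subset of $Y$, the sections of $m\rho K_X$ are those of $mD$. In particular,
\[
R_m:=H^0(W,m\tilde D)\cong H^0(W_c,\sO(m))
\]
is an $\bE$-subspace of $\bF$.

Fix a divisor $L$ on $U$ that is very ample on $G$, of degree $\delta$. If $\dim G=0$, take $L=0$ and $\delta=1$.

A \emph{cover} is a connected finite \'etale morphism $Y_1\to Y$ together with an ample base point free divisor $H$ on $Y_1$. The objects above keep their properties after base change to $Y_1$. When working on a cover we denote these base changes, and the pullbacks of $H$, by the same letters. Freeness on $U$ always refers to $f$.

\begin{thm}\label{t-gen}
There are a $\bQ$-divisor $\Phi$ on $Z$ and positive integers $c,c_0,c_1,j_1$ such that the following hold on every cover, with $\Lambda=c_0D+c_1H$.
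\begin{enumerate}
\item $\Lambda$ is spanning and $\Lambda\succeq D/\rho$.
\item If $L+f^*\Delta\succeq0$, then $L+f^*(\Delta+c\Lambda)$ is free.
\item Let $M$ be a free integral divisor restricting to $jL$ or $jL-K$ on $G$, with $j\ge j_1$. Then the ratios of sections of $K+M+f^*(2\Lambda+H)$ generate $\bK$ over $k$.
\item If $L+f^*\Delta$ is free, then $\Delta+\Phi+\Lambda\succeq0$.
\item $L+f^*(-\Phi+c\Lambda)$ is free.
\end{enumerate}
\end{thm}

Thus, up to bounded multiples of $\Lambda$, the divisor $-\Phi$ is the smallest twist that makes $L$ effective.

\subsection{Proof of points $(1)$--$(3)$ of Theorem \ref{t-gen}}
Fix a cover. Put $\Gamma=(\dim Y+1)H$, and let $\bE_0\subseteq\bE$ be the function field of the image of $|H|$. By \eqref{l-cartier}, $H^0(q\Gamma)$ spans $\bE$ over $\bE_0^q$ for $e\gg0$.

\emph{Point (1).} Remove from $\tilde X$ the divisors exceptional over $W$, and apply Subsection \ref{ss-free} to the morphism to $Y$, with $V=W$. Let $L_W$ be an effective divisor on $\tilde X$ whose restriction to $\tilde X_\eta$ is the pullback of a very ample divisor on $W$. Choose $j_0$ as in point (3) of \eqref{l-cartier}, and so large that $\Theta=K+j_0L_W$ has a section $s\ne0$ on $W$.

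For $m\gg0$ the divisor $m\tilde D+j_0L_W+4m\rho\Gamma$ is free over $Y$, by \eqref{p-wp}. By \eqref{l-module}, \eqref{e-lift} and the choice of $j_0$, the sections of
\[
\Theta+m\tilde D+(4m\rho+2)\Gamma
\]
span $H^0(W,\Theta+m\tilde D)$ over $\bE$. This space contains $sR_m$. The sections extend over the removed divisors, because the discrepancies over $W$ are non-negative. We may therefore restrict them to $U$.

Choose an $\bF$-linear form $\lambda$ on $H^0(G,\Theta)$ with $\lambda(s)=1$. By \eqref{l-coh}, it maps $f_*\sO_U(\Theta)$ into some $\sO_Z(\Delta_0)$. Hence
\[
\bE\cdot H^0\big(Z,mD+(4m\rho+2)\Gamma+\Delta_0\big)\supseteq R_m .
\]
Take $m=q(\kappa+2)$ and $\Lambda_0=(\kappa+2)(D+4\rho\Gamma)+\Gamma$. Multiplying by $H^0(q\Gamma)$, we see that the $\bE_0^q$-span of $H^0(q\Lambda_0+2\Gamma+\Delta_0)$ contains $R_{q(\kappa+2)}$. The latter spans $\bF$ over $\bF^q$ by \eqref{l-cartier}. So $h^0(q\Lambda_0+2\Gamma+\Delta_0)\ge q^{\dim Z}$, and $\Lambda_0$ is big by Kodaira's lemma.

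Set $\Lambda=2\Lambda_0=c_0D+c_1H$. The integers $c_0,c_1$ do not depend on the cover. For $e\gg0$ there is a section $\sigma_e\ne0$ of $q\Lambda_0-2\Gamma-\Delta_0$, and
\begin{equation}\label{e-span}
\bE_0^q\cdot H^0(Z,q\Lambda)\supseteq\sigma_eR_{q(\kappa+2)} .
\end{equation}
Thus $\Lambda$ is spanning. Finally, $\Lambda-D/\rho$ is a positive combination of $\Lambda$ and $H$.

\emph{Point (2).} Apply \eqref{p-wp} to $f$ and $\Lambda$, with $\epsilon=1/(2\delta)$. Since $K_U\sim_\bQ f^*D/\rho$, any $c\ge10\delta$ works.

\emph{Point (3).} Choose $j_1$ so that $K+M$ is very ample on $G$ and point (3) of \eqref{l-cartier} applies to $M$. Both conclusions persist on covers. For $e\gg0$ the space $S=H^0(U,K+qM+qf^*\Lambda)$ spans $H^0(G,K+qM)$ over $\bF$, by \eqref{l-module}. As $R_{q(\kappa+1)}$ spans $\bF$ over $\bF^q$, the set
\[
S_0=\phi^e(\sigma_eR_{q(\kappa+1)}S)
\]
spans $H^0(G,K+M)$ over $\bF$. By \eqref{e-span}, the $\bE_0$-span of $H^0(U,K+M+2f^*\Lambda)$ contains $R_1S_0$. Ratios of elements of $R_1$ generate $\bF$, ratios of elements of $S_0$ generate $\bK$ over $\bF$, and ratios of sections of $H$ generate $\bE_0$. \qed

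\subsection{The relative Cartier operator}\label{ss-rel}
If $\dim G=0$, points (4) and (5) hold with $\Phi=0$. Assume now that $\dim G>0$. The morphism $f$ may be inseparable, so we pass to a separable quotient.

Choose $q_0=p^{e_0}$ with $\bK'=\bK^{q_0}\bF$ separable over $\bF$. Let $U'$ and $G'$ be the normal varieties with structure sheaves $\sO_U\cap\bK'$ and $\sO_G\cap\bK'$. Then $f$ factors as
\[
U\xrightarrow{\ \pi\ }U'\xrightarrow{\ f'\ }Z,
\]
and \eqref{l-coh} applies to $f'$ with $V=G'$. There is a divisor $L'$ on $U'$ with $\pi^*L'=q_0L$. It is ample and base point free on $G'$. Taking $q_0$-th powers of sections shows that $L'+q_0f'^*\Delta$ is free whenever $L+f^*\Delta$ is. Put $K'=K_{U'}-f'^*K_Z$. By separability,
\begin{equation}\label{e-disjoint}
\bK'^q\bF=\bK'^q\otimes_{\bF^q}\bF .
\end{equation}

\begin{lem}\label{l-gram}
On every cover, $K'\preceq4q_0f'^*\Lambda$.
\end{lem}
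\begin{proof}
Let $\operatorname{tr}:\bK'\to\bK^{q_0}$ be the trace of canonical sheaves for the finite morphism $U'\to(U,\sO_U^{q_0})$. It is nonzero and $\bK^{q_0}$-linear.

Let $q=q_0q'$ be large, with $q'=p^{e'}$. Since $\Lambda$ is spanning, there is a basis $u_1,\dots,u_m\in H^0(Z,q\Lambda)$ of $\bK^q\bF=\bK'^{q'}\bF$ over $\bK^q$. Choose $0\ne w\in H^0(K_Z+q\Lambda)$, and put
\[
z_{ij}=\phi_Z^{e'}(wu_iu_j)\in H^0(K_Z+3q_0\Lambda).
\]
By \eqref{e-disjoint}, the rule
\[
\tau(x^{q'}z)=\operatorname{tr}\big(x\,\phi_Z^{e'}(wz)\big)^{q'}\qquad(x\in\bK',\ z\in\bF)
\]
defines a nonzero $\bK^q$-linear form on $\bK^q\bF$. So $\det(\tau(u_iu_j))\ne0$. Replacing $\tau$ by $\tau(x^{q'}\cdot)$ multiplies this determinant by the norm of $x^{q'}$. The extension is purely inseparable of degree $m$, so that norm is $x^{q'm}$. Taking $q'$-th roots, we find $\gamma\ne0$ with
\[
\det(\operatorname{tr}(xz_{ij}))=\gamma x^m\qquad\text{for all }x\in\bK'.
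\]
At the generic point of any prime divisor, let $x$ generate $\sO_{U'}(K')$. Then $xz_{ij}$ lies in $\sO(K_{U'}+3q_0f'^*\Lambda)$, so its trace lies in $\sO_U(q_0(K+3f^*\Lambda))$. It follows that $\gamma$ is a global section of $m(q_0(K+3f^*\Lambda)-\pi^*K')$. Finally, $K\preceq f^*\Lambda$.
\end{proof}

Write $\sE(\Psi)=f'_*\sO_{U'}(\Psi)$, restricted to the smooth locus of $Z$. Duality for the Frobenius of $Z$ turns the Cartier map $F^e_*\sE(K_{U'}+q\Psi)\to\sE(K_{U'}+\Psi)$ into an $\sO_Z$-linear map
\[
\psi^e:\sE(K'+q\Psi)\to F^{e*}\sE(K'+\Psi)\subseteq\sE(q(K'+\Psi)).
\]
The inclusion comes from \eqref{e-disjoint}. Generically, $\psi^e$ is the trace of the relative Frobenius. It is a nonzero $\bK'^q\bF$-linear map $\bK'\to\bK'^q\bF$, independent of $\Psi$, and $\psi^{e+1}=(F^*\psi^e)\circ\psi^1$.

Put $d=\dim G+1$ and
\[
I_e=\psi^e\big(H^0(G',K'+qdL')\big).
\]
This $\bF$-vector space is nonzero for $e\gg0$ by \eqref{l-cartier}, and $I_{e+1}\subseteq F^*I_e$. Hence there is an $e_1$ such that, for $e\ge e_1$, we have $I_{e+1}=F^*I_e$ and $r=\dim I_e>0$ is constant.

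Let $\sI_e\subseteq F^{e*}\sE(K'+dL')$ be the saturated subsheaf with generic stalk $I_e$. Frobenius is flat on the smooth locus, so $\sI_{e+1}=F^*\sI_e$ for $e\ge e_1$. We can therefore choose a $\bQ$-divisor $\Phi$ such that
\begin{equation}\label{e-Phi}
\det\sI_e\sim rqdq_0\,\Phi\qquad\text{for all }e\ge e_1.
\end{equation}
Let $v_1,\dots,v_r$ be a basis of $I_{e_1}$, and put $q_1=p^{e_1}$. By \eqref{l-field}, this basis is linearly independent over $\bK'^{q_1q_2}\bF$ for some $q_2=p^{e_2}$. By \eqref{e-disjoint}, the basis $v_i^{q/q_1}$ of $I_e$ is then linearly independent over $\bK'^{qq_2}\bF$ for all $e\ge e_1$.

These constructions commute with \'etale base change. So the same $\Phi$ and $q_2$ serve on every cover.

\subsection{Proof of points $(4)$ and $(5)$ of Theorem \ref{t-gen}}\label{ss-det}
Fix a cover. We write $O(1)$ for a $\bQ$-divisor on $Z$ that stays in a finite set as $e$ varies.

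\emph{Point (4).} By \eqref{l-module}, there are divisors $\Delta_e=qdq_0\Delta+O(1)$ such that $\sE(K'+qdL')(\Delta_e)$ is generically globally generated. Applying $\psi^e$, the same holds for $\sI_e(\Delta_e)$, so its determinant is effective. By \eqref{e-Phi}, this gives $\Phi+\Delta+O(1)/q\succeq0$. Since $\Lambda$ is big, the claim follows by taking $e\gg0$.

\emph{Point (5).} Let $t_0$ be the infimum of the positive rational $t$ for which $L+f^*(-\Phi+t\Lambda)$ is free. It is finite because $\Lambda$ is big. We must bound it independently of the cover. Take a rational $t>t_0$, and put
\[
\Delta=-\Phi+t\Lambda,\qquad l=(2q_2-1)d .
\]

We claim that for $e\gg0$ there is a divisor $\Delta_e=qq_0(l\Delta+4\Lambda)+O(1)$ such that the sections of
\[
\Theta_e=(1-q)K'+qlL'+f'^*\Delta_e
\]
span $\bK'$ over $\bK'^{qq_2}\bF$. By \eqref{l-gram}, some multiple $i_0(4q_0f'^*\Lambda-K')$ has a section $\sigma\ne0$. Write $q=i_0i+i'$ with $0\le i'<i_0$. Since $ql\ge dqq_2$, the space $H^0(G',(1-i')K'+qlL')$ spans $\bK'$ over $\bK'^{qq_2}$, by \eqref{l-cartier}. By \eqref{l-module}, it is spanned over $\bF$ by global sections after a twist by $qlq_0\Delta+O(1)$. Multiplying these by $\sigma^i$ proves the claim.

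The pairing $(x,y)\mapsto\psi^{e+e_2}(xy)$ on $\bK'$ is nondegenerate over $\bK'^{qq_2}\bF$. So there are $x_1,\dots,x_r\in H^0(U',\Theta_e)$ with
\[
\det\big(\psi^{e+e_2}(x_iv_j^{q/q_1})\big)\ne0 .
\]
If $v$ is a local section of $\sI_e\subseteq\sE(q(K'+dL'))$, then $x_iv$ is a local section of $\sE(K'+2dqq_2L')(\Delta_e)$. Applying $\psi^{e+e_2}$ and taking the determinant therefore gives a nonzero $\sO_Z$-linear map
\[
\det\sI_e\to\sE\big(rqq_2(K'+2dL')\big)(r\Delta_e).
\]
Pull the resulting effective divisor back to $U$ and divide by $rqq_0$. Use \eqref{l-gram} and \eqref{e-Phi}, and absorb $O(1)/q$ in one copy of $\Lambda$. Since $l+d=2dq_2$, we obtain
\[
2dq_2(L-f^*\Phi)+(lt+4q_2+5)f^*\Lambda\succeq0 .
\]
By point (2), with the constant $10\delta$,
\[
t_0\le\Big(1-\frac1{2q_2}\Big)t+5+10\delta .
\]
Letting $t\to t_0$ gives $t_0\le2q_2(5+10\delta)$. Any larger integer $c$ satisfies both (2) and (5). \qed

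\section{Geometric consequences}

Let $a:X\to A$ be as in \eqref{t-main}. We apply Section 3 to $X\to Y$, and we omit pullback signs for divisors coming from abelian varieties.

\subsection{The abelian variety $B$}
Let $\mathcal S$ be the set of divisors on $U$ that are $\bQ$-linearly equivalent to $s(L-f^*\Phi)+s'f^*D$ for some rational $s>0$ and $s'$. It is closed under addition and under adding $K$. For $\Psi\in\mathcal S$ put
\[
V(\Psi)=\{P\in\hat A\mid H^0(U,\Psi+P)\ne0\}.
\]
This set is closed by \eqref{l-coh}, and $V(\Psi)+V(\Psi')\subseteq V(\Psi+\Psi')$.

Let $\hat C\subseteq\hat A$ be the abelian subvariety generated by the sets $V-V$, where $V$ runs over the irreducible components of all the $V(\Psi)$. Choose a complementary abelian subvariety $\hat B$. Dualizing gives an isogeny $A\to B\times C$. Fix very ample divisors $H_B$ and $H_C$ on the factors.

Suppose that $C\ne0$. A finite sum of components $V$ is a translate of $\hat C$, so $P_0+\hat C\subseteq V(\Psi_0)$ for some $\Psi_0\in\mathcal S$ and $P_0\in\hat A$. By \eqref{l-dominate},
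\begin{equation}\label{e-dom}
\Psi_0+P_0\succeq\epsilon H_C\qquad\text{for some }\epsilon>0 .
\end{equation}

\begin{lem}\label{l-B}
\begin{enumerate}
\item For $\Psi\in\mathcal S$ and $i\ge0$, there are only finitely many $P\in\hat B$ with $H^0(U,\Psi+iH_C+P)\ne0$.
\item $D+tH_B$ is big on $Z$ for some $t>0$.
\end{enumerate}
\end{lem}
\begin{proof}
If $C=0$, these follow from the definition of $\hat C$ and from point (1) of \eqref{t-gen}. Assume that $C\ne0$.

(1) By \eqref{e-dom}, $m(\Psi_0+P_0)-iH_C$ has a section for some $m>0$. So the set in question lies in $V(\Psi+m\Psi_0)-mP_0$. This is contained in finitely many translates of $\hat C$, each of which meets $\hat B$ in a finite set.

(2) Rescale \eqref{e-dom} as $L+f^*(-\Phi+s'D+P-\epsilon H_C)\succeq0$, with $P\in\hat A(k)\otimes\bQ$ and $\epsilon>0$. For $p\nmid N$, take as cover a component of the base change of $Y$ by $[N]$ on $B\times C$. Let $H$ be the pullback of $H_B+H_C$ from the source of $[N]$, so that $N^2H\equiv H_B+H_C$ on the cover. Points (2) and (4) of \eqref{t-gen} give
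\[
s'D+P-\epsilon H_C+c'(c_0D+c_1H)\succeq0 ,
\]
where $c'\ge c+1$ is fixed, independently of $N$, so that $s''=s'+c'c_0>0$.

For $N\gg0$ the divisor $\frac\epsilon2(H_B+H_C)-P-c'c_1H$ is ample on the cover of $Y$. Adding it, we get $s''D+\frac\epsilon2(H_B-H_C)\succeq0$, first on the cover and then on $Z$. Now add $\epsilon/(2c_1)$ times the big divisor $c_0D+c_1(H_B+H_C)$.
\end{proof}

\subsection{An algebra of homogeneous bundles}
Fix $j\ge j_1$ with $j\Phi$ integral, and put
\[
M_0=j(L-f^*\Phi)+(jc+3)c_0f^*D,\qquad c_2=(jc+3)c_1+1 .
\]
On any cover, $M'=j(L+f^*(-\Phi+c\Lambda))+f^*\Lambda$ and $M'-K$ are free, by points (1) and (5) of \eqref{t-gen}. By point (3), each of the divisors
\begin{equation}\label{e-bir}
M_0+c_2H,\qquad K+M_0+c_2H
\end{equation}
defines a birational map.

Put $M=M_0+c_2H_C$. Write $b$ for the morphisms to $B$, and $\sF(\Psi)=b_*\sO_U(\Psi)$. By \eqref{l-B}, Lemma \ref{l-FM} applies to $\sF(iM)$ and $\sF(K+iM)$ for all $i\ge1$. Let $k_B\subseteq\bK$ be the function field of $b(X)$.

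\begin{lem}\label{l-ratios}
The map $h\sF(K+M)\to\sF(K+M)$ is nonzero. The ratios of local sections of the image of $h\sF(M)\to\sF(M)$ generate $\bK$ over $k_B$.
\end{lem}
\begin{proof}
For $p\nmid N$, take as cover a component of the base change of $Y$ by $[N]:B\to B$. Let $H$ be the sum of $H_C$ and the pullback of $H_B$ from the source of $[N]$. The sections of the divisors \eqref{e-bir} are then sections of $([N]^*\sF(M))(c_2H_B)$ and $([N]^*\sF(K+M))(c_2H_B)$. For $N\gg0$ they come from the homogeneous bundles, by point (2) of \eqref{l-FM}. This proves the first claim.

Let $\bK_0$ be the field generated over $k_B$ by the ratios in the second claim. The function field of the cover of $U$ is then the compositum of $\bK_0$ with a Galois extension of $k_B$ of degree dividing $N^{2\dim B}$. So $[\bK:\bK_0]$ divides $N^{2\dim B}$. Two coprime values of $N$ give $\bK_0=\bK$.
\end{proof}

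\begin{prop}\label{p-inj}
The map $h\sF(iM)\to\sF(iM)$ is injective for every $i\ge1$.
\end{prop}
\begin{proof}
Let $n=\dim X$ and $\sF'=\sF(K+(n+1)M)$. Let $\sK$ be the kernel in question, and $\sK'$ the kernel of $h\sF'\to\sF'$. For $q>i$ consider the homogeneous bundle
\[
\sV=h\sF(K+M)\otimes h\sF(M)^{\otimes(q(n+1)-i-1)} .
\]
By \eqref{l-ratios}, there are at most $n$ ratios of local sections of $h\sF(M)$, with a common denominator, that generate $\bK$ over $\bK^pk_B$. Their monomials with exponents less than $q$ span $\bK$ over $\bK^qk_B$. Hence the image of $\sV$ in $\bK$ spans $\bK$ over $\bK^qk_B$.

Multiplication followed by $\phi^e$ gives a map $F^e_*(\sF(iM)\otimes\sV)\to\sF'$. Since $\omega_B$ is trivial, duality turns it into a map
\[
\theta:\sF(iM)\to F^{e*}\sF'\otimes\sV^\vee .
\]
If $\theta(s)=0$, then $\phi^e(s\bK)=0$ by the spanning property, so $s=0$. Thus $\theta$ is injective.

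The bundle $F^e_*(h\sF(iM)\otimes\sV)$ is homogeneous, so its map to $\sF'$ factors through $h\sF'$. This gives a map of homogeneous bundles
\[
\tilde\theta:h\sF(iM)\to F^{e*}h\sF'\otimes\sV^\vee
\]
lying over $\theta$. It follows that $\ker\tilde\theta\subseteq\sK$ and $\tilde\theta(\sK)\subseteq F^{e*}\sK'\otimes\sV^\vee$.

Choose an ample line bundle $H$ on $B$ with $\sK\otimes H$ globally generated. Apply point (2) of \eqref{l-FM} to $\sF'$, with $\alpha=F^e$ and $H'=H\otimes P$. For $e\gg0$ it shows that $H^0(F^{e*}\sK'\otimes H\otimes P)=0$ for all $P\in\hat B$. Since $\sV^\vee$ is an iterated extension of such $P$, we get $\Hom(\sK,F^{e*}\sK'\otimes\sV^\vee)=0$.

Therefore $\sK=\ker\tilde\theta$ is homogeneous. Its inclusion in $h\sF(iM)$ becomes zero in $\sF(iM)$, so $\sK=0$ by point (1) of \eqref{l-FM}.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}
Put $\sA_0=\sO_B$, and for $i\ge1$ let $\sA_i$ be the image of $\operatorname{Sym}^ih\sF(M)\to\sF(iM)$. This map factors through $h\sF(iM)$, so $\sA_i$ is homogeneous by \eqref{p-inj}. As $\sA_1\ne0$, the morphism $b$ is dominant. By \eqref{l-ratios},
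\[
\bar X=\operatorname{Proj}_B\textstyle\bigoplus_i\sA_i
\]
is a projective variety birational to $X$.

\medskip\noindent\textbf{Step 1.} \emph{The weights of $\sA_1$ differ by torsion points.}

Suppose not. Then there is a homomorphism from the group generated by these weights to $\mathbb Z$ that takes two different values on them. It grades $\bigoplus\sA_i$ and defines a nontrivial action of $\mathbb G_m$ on $\bar X$. Hence $\bK=\bK_0(t)$, where $\bK_0$ is the field of invariants and $t$ is homogeneous of least positive degree.

Maps from $\mathbb P^1_{\bK_0}$ to $A$ are constant, so $\bE\subseteq\bK_0$. A nonzero pluricanonical form on the regular projective variety $W$ is regular along every divisorial valuation trivial on $\bE$. It would therefore give a nonzero pluricanonical form on $\mathbb P^1_{\bK_0}$, which is impossible.

\medskip\noindent\textbf{Step 2.} \emph{Construction of the action.}

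Replace $\sA_i$ by $\sA_i\otimes P^{-i}$, where $P$ is a weight of $\sA_1$. This does not change $\bar X$. By Step 1 and Subsection \ref{ss-av}, $[n]^*\sA_1$ is trivial for some $n>0$, and then so are all the $[n]^*\sA_i$. Thus
\[
\bar X\times_{B,[n]}B\cong\bar X_0\times B .
\]
The group scheme $B[n]$ acts diagonally on this product, through its representations on the spaces $H^0([n]^*\sA_i)$. Translations of the second factor commute with it. So they descend to an action of $B$ on $\bar X$ with $b(x\cdot y)=b(y)+nx$.

The rational map $\bar X\dashrightarrow A$ is a morphism on the smooth locus, which is $B$-invariant. By rigidity, $a(x\cdot y)=a(y)+\iota(x)$ for a homomorphism $\iota:B\to A$. Its composition with $A\to B$ is $[n]$, so $\ker\iota$ is finite. Let $X^\natural$ be the normalization of the closure of the graph of $\bar X\dashrightarrow A$. The action lifts to $X^\natural$.

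\medskip\noindent\textbf{Step 3.} \emph{Computation of $\kappa(X)$.}

The sheaf $b_*\sO_{X^\natural}(mK_{X^\natural})$ is equivariant for the action of $B$ on itself through $[n]$. So its pullback by $[n]$ is trivial. It contains $\sP_m=b_*\omega_X^m$ as the subsheaf of forms that are regular along all divisorial valuations centered over the given open set. This description is invariant under $B(k)$. Hence $\sP_m$ is homogeneous, and $[n]^*\sP_m$ is trivial.

Let $X_\beta$ be the generic fiber of $X\to B$. The inequality $h^0(\sP_m)\le\operatorname{rk}\sP_m$ gives $\kappa(X)\le\kappa(X_\beta)$.

For the reverse inequality, let $\nu:X_1\to X$ be the normalization of a component of $(X\times_{B,[n]}B)_{\rm red}$. Since $[n]^*\sP_m$ is globally generated, the span of $H^0(X_1,m\nu^*K_X)$ over the function field of the source of $[n]$ contains $H^0(X_\beta,mK)$. As $\nu$ is finite and surjective,
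\[
\kappa(X)=\kappa(X_1,\nu^*K_X)\ge\kappa(X_\beta).
\]
Finally, $\sP_{m\rho}\cong b_*\sO_Z(mD)$, and $D$ is big on the generic fiber of $Z\to B$ by \eqref{l-B}. Therefore
\[
\kappa(X)=\kappa(X_\beta)=\dim Z-\dim B=\kappa(X_\eta)+\dim a(X)-\dim B .
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{t-zero} and Corollary \ref{c-iitaka}}
In the situation of \eqref{t-main}, the action of $B$ descends to the Stein factorization $Y$ of $X^\natural\to A$. It has finite stabilizers there, so $\dim B\le\dim Y$.

\begin{proof}[Proof of \eqref{t-zero}]
Since $\kappa(X)=0$, we have $\kappa(X_\eta)\ge0$. So $X_\eta$ has a regular good minimal model under either hypothesis. By \eqref{t-main}, $\kappa(X_\eta)=0$ and $\dim Y=\dim B$. Then $Y$ is a single $B$-orbit, hence an abelian variety. By the universal property of the Albanese morphism, the finite map $Y\to A$ has a section, so it is an isomorphism. Since $b_1(X)=2\dim A$, this proves (1).

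If $b_1(X)=2\dim X$, then $a$ is a fibration of relative dimension zero, hence birational. The converse follows from the birational invariance of the Albanese variety. This proves (2).

Finally, $\iota$ is an isogeny, and $(y,x)\mapsto(x\cdot y,x)$ is an isomorphism $X^\natural_0\times B\to X^\natural\times_AB$. This proves (3).
\end{proof}

\begin{proof}[Proof of \eqref{c-iitaka}]
We may assume that $\kappa(X_\eta)\ge0$. Apply \eqref{t-main} to $X\to S\to\operatorname{Alb}(S)$. The morphism $S\to Y$ is birational, so $h^0(mK_S)\le h^0(mK_Y)$. As in Step 3, $[n]^*b_*\sO_Y(mK_Y)$ is trivial. Hence
\[
h^0(mK_Y)\le\operatorname{rk}b_*\sO_Y(mK_Y)=O(m^{\dim Y-\dim B}).
\]
Thus $\kappa(S)\le\dim Y-\dim B=\kappa(X)-\kappa(X_\eta)$.
\end{proof}

\end{document}
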